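\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\abs}{\mathrm{abs}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[Marked Points on Arbitrary Surfaces]{Marked Points on Arbitrary Translation Surfaces: \\ Sharp Bounds on Periodic Points, Sections, and Illumination}
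\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of periodic points on a translation surface in terms of the genus alone. A primitive surface of genus $g\ge2$ has at most $94(g-1)$ periodic points, whatever its orbit closure, and linear growth is optimal. For $g\ge110$, the largest number of periodic points on a genus $g$ surface that is not a torus cover is exactly $4\lfloor g^2/4\rfloor+8$. Uniform bounds follow for holomorphic sections of the universal curve and for the finite blocking problem.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies $\GL(2,\R)$-invariant point markings over arbitrary orbit closures of translation surfaces. We determine how many periodic points a surface of large genus can have, and draw consequences for holomorphic sections and finite blocking.

\head{Background.} Let $(X,\omega)$ be a translation surface of genus $g$ and let $\Sigma$ be the zero set of $\omega$. A finite set $S\subset X\setminus\Sigma$ is \emph{generic} if marking it raises the dimension of the $\GL(2,\R)$ orbit closure by $|S|$. A point $p\notin\Sigma$ is \emph{periodic} if $\{p\}$ is not generic. The surface is \emph{primitive} if it is not a translation cover of degree greater than one of another surface. Translation covers may be branched.

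Torus covers have infinitely many periodic points. All other surfaces have finitely many, by Gutkin-Hubert-Schmidt~\cite{GHS} and M\"oller~\cite{Mol} for Veech surfaces and by Eskin-Filip-Wright~\cite{EFW} in general.

\head{Holomorphic Sections of the Universal Curve.} Apisa~\cite[Theorem 1.1]{Api} proved that a holomorphic section of the universal curve, over a finite orbifold cover of a variety containing the Teichm\"uller disk of $(X,\omega)$, meets $X$ in a zero or a periodic point. So any bound on periodic points is a bound on the points that sections can mark.

For nonarithmetic Veech surfaces, M\"oller~\cite{Mol} deduced from work of Buium~\cite{Bui} a bound that depends only on $g$ but grows very quickly. Shinomiya~\cite{Shi} gave a bound that also depends on the Veech group. In the algebraically primitive case the periodic points form a torsion packet~\cite{Mol}, so Looper-Silverman-Wilms~\cite{LSW} gives the bound $16g^2+32g+124$. We obtain a linear bound.

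\begin{thm}\label{T:Veech}
A nonarithmetic Veech surface has at most $12(g-1)+|\Sigma|$ periodic points. Hence the holomorphic sections over finite orbifold covers of its Teichm\"uller curve mark at most $16(g-1)$ of its points.
\end{thm}

\head{Finite Blocking on Translation Surfaces.} Two points are \emph{finitely blocked} if some finite set of other points meets every straight segment joining them. This includes the case where neither point illuminates the other. On a surface that is not a torus cover, each point is finitely blocked from only finitely many points (see Leli\`evre-Monteil-Weiss~\cite{LMW} and Apisa-Wright~\cite{AW}). We make this uniform.

\begin{thm}\label{T:block}
On a primitive translation surface of genus $g\ge2$, no point is finitely blocked from more than $96(g-1)$ points.
\end{thm}

\head{Marked Points on Arbitrary Translation Surfaces.} The main theorem of Apisa~\cite{Api} concerns surfaces of genus at least two whose orbit is dense in a component of a stratum. It says that a non-generic set exists only in a hyperelliptic component, where it must contain a Weierstrass point or a pair exchanged by the hyperelliptic involution. In particular, these surfaces have at most $2g+2$ periodic points.

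Periodic points have since been listed for strata of quadratic differentials~\cite{AW}, in genus two~\cite{Api2}, and on several families of Veech surfaces (for example~\cite{ASZ,Fre}). For any orbit closure, Apisa-Wright~\cite{AW} reduced the description of non-generic sets to that of periodic points. Beyond Veech surfaces, however, we know of no earlier bound on their number in terms of the genus. The next theorem has no hypothesis on the orbit closure.

\begin{thm}\label{T:prim}
A primitive translation surface $(X,\omega)$ of genus $g\ge2$ has at most $94(g-1)$ periodic points. Every non-generic set contains one of these points or two points exchanged by an involution that negates $\omega$.
\end{thm}

The new assertion is the first one; the second is the theorem of Apisa-Wright. Weierstrass points show that the order of growth in Theorems~\ref{T:Veech} and~\ref{T:prim} is optimal. Without primitivity the growth is quadratic, and in large genus we find the exact maximum.

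\begin{thm}\label{T:max}
Let $N(g)$ be the supremum of the number of periodic points over all genus $g$ translation surfaces that are not torus covers. Then $N(g)\le g^2+90g$ for all $g\ge 2$, and
\[ N(g)=4\lfloor g^2/4\rfloor+8\qquad\text{for all } g\ge110 .\]
The maximum is attained by covers of surfaces in the golden eigenform locus.
\end{thm}

\begin{rem}
Theorem~\ref{T:prim} counts periodic points without listing them, so it does not replace the classifications above where they apply. We do not expect $94$ to be the best constant. The lower bound in Theorem~\ref{T:max} holds for all $g\ge3$, but we have not proved the matching upper bound for $3\le g<110$. It would follow if $94$ could be replaced by $8$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{T:block} given Theorem~\ref{T:prim}:]
By Apisa-Wright~\cite[Section 3]{AW}, two finitely blocked points are either both zeros or periodic points, or have the same image in the minimal half-translation surface covered by $(X,\omega)$. For a primitive surface this covering has degree at most two, and its deck group preserves the set of zeros and periodic points. That set has at most $96(g-1)$ elements.
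\end{proof}

\head{Organization.} Section~\ref{S:cover} deduces Theorem~\ref{T:max} from Theorem~\ref{T:prim}. In Section~\ref{S:eta} we use work of Filip to attach a second one-form to the surfaces in an orbit closure. Differentiating its periods twice gives a system of quadratic equations for periodic points (Section~\ref{S:eq}). Detecting torsion by differentiating periods is an idea of Manin~\cite{Man}, developed by Buium~\cite{Bui}. The difficulty here is that the number of unknowns grows with the dimension of the orbit closure. Section~\ref{S:main} handles this with Kneser's theorem from additive combinatorics, and reduces Theorems~\ref{T:Veech} and~\ref{T:prim} to two statements proved in the last two sections.

\section{Background}

Let $\N$ be the orbit closure of a marked surface $(X,\omega;P)$. By Eskin-Mirzakhani~\cite{EM} and Eskin-Mirzakhani-Mohammadi~\cite{EMM}, it is an immersed connected orbifold, given locally in period coordinates by a subspace $T\subset H^1(X,\Sigma\cup P;\C)$ defined over $\R$. The image $T_\abs$ of $T$ in $H^1(X;\C)$ has even dimension $2r$~\cite{AEM}, and $r$ is called the rank. By Wright~\cite{Wfield}, the smallest field $\K$ over which $T$ is defined is a number field, and the Galois conjugates of $T_\abs$ are independent. If $r=1$ and $\K=\Q$, then $(X,\omega)$ is a torus cover.

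\begin{thm}[Filip~\cite{Fil1,Fil2}]\label{T:Filip}
The field $\K$ is totally real. For an embedding $\sigma:\K\to\R$, let $H_\sigma$ be the space of holomorphic one-forms whose class lies in the conjugate $T_\abs^\sigma$. Then $T^\sigma_\abs=H_\sigma\oplus\overline{H_\sigma}$, the spaces $H_\sigma$ form a holomorphic bundle over $\N$, and the relative class of every form in $H_\sigma$ lies in $T^\sigma$.
\end{thm}

The last assertion is the twisted torsion theorem~\cite[Theorem 1.3]{Fil2}, written in terms of periods. Filip works without marked points. The marked case follows by pulling back to a Galois cover ramified over every point of $P$.

\begin{thm}[Wright~\cite{Wcyl}, Corollary 3.4 and Section 8]\label{T:cyl}
There is a horizontally periodic surface in $\N$, with core curves $\gamma_1,\dots,\gamma_l$ of lengths $c_1,\dots,c_l$, such that
\[ \{\xi\in T:\xi(\gamma_i)=0\text{ for all }i\}=T\cap\operatorname{span}(\gamma_1^*,\dots,\gamma_l^*) \]
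and this space has codimension $r$ in $T$. The subspace $\Lambda=\{n\in\R^l:\sum n_ic_i\gamma_i^*\in T\}$ is defined over $\Q$.
\end{thm}

Here cylinders are bounded by zeros and marked points, and $\gamma_i^*$ is the relative class dual to $\gamma_i$. For the last sentence, note that by \cite[Corollary 3.4]{Wcyl} the space $\Lambda$ contains the smallest rational subspace through the vector of moduli. Changing heights makes that vector generic in $\Lambda$.

A primitive surface has at most one involution negating $\omega$, and we call it $J$ when it exists. A map of degree greater than one from such a surface to a half-translation surface lifts to the holonomy double cover, so it must be the quotient by $J$. Thus \cite[Theorem 1.3]{AW} takes the following form.

\begin{thm}[Apisa-Wright~\cite{AW}]\label{T:AW}
On a primitive surface of genus at least two, every non-generic set contains a periodic point or two points exchanged by $J$.
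\end{thm}

\begin{thm}[M\"oller~\cite{Mol}, Kumar-Mukamel~\cite{KM}, Apisa~\cite{Api2}]\label{T:two}
A primitive surface of genus two has at most eight periodic points. A surface whose orbit closure is the golden eigenform locus has exactly eight: the six Weierstrass points and the two golden points.
\end{thm}

For subspaces $\cA,\cA'$ of the algebra $\C^S$ of functions on a finite set, let $\cA\cA'$ be the span of all products. We need the following linear version of Kneser's theorem.

\begin{thm}[Mirandola-Z\'emor~\cite{MZ}, Theorem 3.3]\label{T:Kneser}
If $\cA$ and $\cA'$ contain the constants, then there is a partition $S=\bigsqcup S_i$ such that
\[ \dim\cA\cA'\ge\sum_i\left(\dim\cA|_{S_i}+\dim\cA'|_{S_i}-1\right). \]
\end{thm}

The inequality in~\cite{MZ} reads $\dim\cA\cA'\ge\dim\cA+\dim\cA'-\dim\mathrm{St}$, where $\mathrm{St}$ is the algebra of functions preserving $\cA\cA'$. To get the form above, take the $S_i$ to be the supports of the minimal idempotents of $\mathrm{St}$ and apply the inequality on each $S_i$.

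\section{Branched Covers - Proof of Theorem~\ref{T:max}}\label{S:cover}

In this section we assume Theorem~\ref{T:prim}.

\begin{ass}
The map $\pi:X\to Y$ is a translation cover of degree $\delta$, and $Y$ is primitive of genus $h\ge2$. The set $S$ consists of the branch values of $\pi$ that are regular points of $Y$. We put $J(S)=\emptyset$ if $Y$ has no involution $J$.
\end{ass}

Every surface that is not a torus cover admits such a map: take a translation cover of maximal degree.

\begin{lemma}\label{L:cover}
A regular point $p\in X$ is periodic if and only if $\pi(p)$ is periodic on $Y$ or lies in $S\cup J(S)$.
\end{lemma}
\begin{proof}
A cover of given degree is determined up to finitely many choices by its base and branch values, and pullback is injective and linear in period coordinates. So the orbit closures of $X$ and $(Y;S)$ have equal dimension, and so do those of $(X;p)$ and $(Y;S\cup\{\pi(p)\})$.

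Choose a maximal subset $S_0\subset S$ containing no periodic point and no pair exchanged by $J$. Adding periodic points or points of $S\cup J(S)$ to $S_0$ does not raise the dimension of the orbit closure. Adding any other regular point does, by Theorem~\ref{T:AW}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:max}:]
Put $m=\delta(h-1)\le g-1$. The total ramification of $\pi$ is $2(g-1-m)$, which bounds $|S|$. A point of $S$ has at most $\delta-2$ regular preimages, and its image under $J$ has at most $\delta$. Let $N_X$ and $N_Y$ be the numbers of periodic points. Lemma~\ref{L:cover} gives
\begin{equation}\label{E:cover}
N_X\le \delta N_Y+4(\delta-1)(g-1-m).
\end{equation}
Since $m\ge\delta$, Theorem~\ref{T:prim} gives $N_X\le94(g-1)+(g-2)^2\le g^2+90g$.

If $h=2$, then $m=\delta$ and Theorem~\ref{T:two} gives
\[ N_X\le 8+4(\delta-1)(g+1-\delta)\le 8+4\lfloor g^2/4\rfloor . \]
If $h\ge3$, then $\delta\le m/2$ and Theorem~\ref{T:prim} gives
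\[ N_X\le 94m+(2m-4)(g-1-m)=188+2(m-2)(g+46-m)\le188+\tfrac12(g+44)^2 . \]
The right side is less than $g^2+7$ when $g\ge110$. This proves the upper bounds.

For the lower bound let $g\ge3$ and $\delta=\lfloor g/2\rfloor+1$. Take a surface $Y$ whose orbit closure is the golden eigenform locus, and a generic set $S\subset Y$ of $2(g-1-\delta)$ points. Define a connected cover of degree $\delta$ by sending one standard generator of the surface group to a $\delta$-cycle, the other three to the identity, and each loop around a point of $S$ to one fixed transposition. The cover has genus $g$. Its absolute periods span a group of rank four, so it is not a torus cover. By Lemma~\ref{L:cover}, equality holds in \eqref{E:cover} with $N_Y=8$, so $N_X=8+4\lfloor g^2/4\rfloor$.
\end{proof}

\section{A Second One-Form over Every Orbit Closure}\label{S:eta}

The following assumption holds for the rest of the paper.

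\begin{ass}
The surface $(X,\omega)$ has genus $g$ and is not a torus cover, and $P$ is a finite set of periodic points. The orbit closure $\N$ of $(X,\omega;P)$ has dimension $e+1$ and rank $r$.
\end{ass}

Because the points of $P$ are periodic, $T$ injects into $H^1(X,\Sigma;\C)$. A \emph{slice} is a small ball $B$ in an affine hyperplane $\{\xi:\xi(\gamma_0)=1\}$ of a period chart of $\N$, where $\gamma_0$ is an absolute homology class. Let $V$ be its tangent space, so $\dim V=e\ge1$. Over $B$ we have a family $\cX\to B$ of surfaces $(X_t,\omega_t)$, and the points of $\Sigma\cup P$ extend to sections. ``Period'' will mean a period over $H_1(X,\Sigma\cup P)$. The periods of $\omega_t$ are affine functions of $t$.

\begin{prop}\label{P:eta}
There are a slice $B$ and a holomorphic family of one-forms $\eta_t$ on $X_t$, nowhere proportional to $\omega_t$, with the following properties.
\begin{enumerate}
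\item The span $\cW$ of the periods of $\eta_t$, viewed as functions on $B$, contains the constants. For each $t$, the map $f\mapsto df(t)$ is an isomorphism $\cW/\C\to V^*$.
\item If $r\ge2$, then the divisor of common zeros of $\omega_t$ and $\eta_t$ is the base divisor of $H_{\mathrm{id}}$.
\end{enumerate}
\end{prop}
\begin{proof}
We will choose $\eta_t\in H_\sigma$ for some $\sigma$, with $\eta_t(\gamma_0)=1$. By Theorem~\ref{T:Filip}, the relative class $[\eta_t]$ then lies in an $e$-dimensional affine hyperplane of $T^\sigma$. So (1) holds once $t\mapsto[\eta_t]$ is an immersion.

\head{Case 1: $r\ge2$.} Choose a slice on which the base divisor of $H_{\mathrm{id}}$ has constant degree. At its center, a general form in $H_{\mathrm{id}}$ shares only the base divisor with $\omega$. Subtract a multiple of $\omega$ so that its $\gamma_0$-period is zero, and extend it to a holomorphic section $\eta'_t$ of $H_{\mathrm{id}}$ with $\eta'_t(\gamma_0)=0$. For small $\varepsilon\ne0$, the family $\eta_t=\omega_t+\varepsilon\eta'_t$ has the required properties near the center.

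\head{Case 2: $r=1$.} Since $\K\ne\Q$, we may fix $\sigma\ne\mathrm{id}$. Take the surface of Theorem~\ref{T:cyl}, scaled so that $c_1=1$, and put $\gamma_0=\gamma_1$. The $\gamma_i$ all vanish on one hyperplane of $T$, so $\xi(\gamma_i)=c_i\xi(\gamma_1)$ on $T$. Hence $c_i\in\K$ and $\xi(\gamma_i)=\sigma(c_i)\xi(\gamma_1)$ on $T^\sigma$. Also, $V$ is identified with $\Lambda\otimes\C$.

The real functional $\gamma_1$ is nonzero on $H_\sigma\oplus\overline{H_\sigma}$, so it is nonzero on the line $H_\sigma$. Let $\eta\in H_\sigma$ be the form with $\eta(\gamma_1)=1$. It is not proportional to $\omega$ because $\sigma\neq\mathrm{id}$.

For $n\in\Lambda$, twist the $i$th cylinder by $n_ic_i$, and let $E(n)$ be the class $[\eta]$ on the resulting surface. For $n'\in\Lambda\cap\Z^l$, the twists $n$ and $n+n'$ give the same surface, with markings that differ by a Dehn multitwist. The multitwist acts by $\xi\mapsto\xi+\sum n_i'\xi(\gamma_i)\gamma_i^*$. It preserves $T$, and hence $T^\sigma$. Therefore
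\[ E(n+n')=E(n)+L(n'),\qquad\text{where } L(n')=\sum n_i'\sigma(c_i)\gamma_i^*. \]
The $\gamma_i^*$ are linearly independent, so $L$ has a linear left inverse $\lambda$ with values in $\Lambda\otimes\C\cong\C^e$. The map $\lambda\circ E-\mathrm{id}$ is periodic on $\Lambda$. By Stokes' theorem, $\lambda\circ E$ and $\mathrm{id}$ pull back $dz_1\wedge\dots\wedge dz_e$ to forms with the same nonzero integral over the compact torus $\Lambda/(\Lambda\cap\Z^l)$. So the holomorphic map $t\mapsto[\eta_t]$ is an immersion at some point of this torus. Center the slice there.
\end{proof}

\begin{ass}\label{A:gen}
Fix $B$ and $\eta$ as in Proposition~\ref{P:eta}, and put $\varphi=\eta/\omega$. On each fiber this is a nonconstant function of degree at most $2g-2$. After replacing $B$ by a smaller ball, we assume that the points of $\Sigma\cup P$, the zeros of $\eta$, and the critical points of $\varphi$ form a collection of disjoint sections. We also assume that the orders of $\omega$ and $\eta$ and the local degree of $\varphi$ are constant along each section.
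\end{ass}

\begin{lemma}\label{L:crit}
Let $\psi=\varphi/f$, where $f$ is a nowhere zero holomorphic function on $B$. Outside a proper analytic subset of $B$, the differentials of the finite critical values of $\psi$ span $V^*$.
\end{lemma}
\begin{proof}
If not, the critical values are constant along some nonconstant holomorphic arc in $B$. Along the arc, the covers $\psi:X_t\to\mathbb P^1$ have fixed branch values and fixed ramification, so they form a trivial family. In particular $X_t$ and $H_{\mathrm{id}}$ are constant.

If $r=1$, then $\omega_t$ spans $H_{\mathrm{id}}$. If $r\ge2$, then the divisor of $\omega_t$ is the polar divisor of $\psi$ plus the base divisor of $H_{\mathrm{id}}$. In both cases $\omega_t$ is constant up to scale, and so it is constant because $\omega_t(\gamma_0)=1$. This contradicts the injectivity of $T\to H^1(X,\Sigma;\C)$.
\end{proof}

\section{Quadratic Equations for Periodic Points}\label{S:eq}

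Let $Z$ and $W$ be the multivalued functions on $\cX$ obtained by integrating $\omega_t$ and $\eta_t$ from points of $\Sigma\cup P$. Two branches of $Z$ differ by an affine function of $t$, and two branches of $W$ differ by an element of $\cW$. Away from $\Sigma$ the pair $(t,Z)$ is a coordinate system, and $W_Z=\varphi$. In this section, subscripts $v,w\in V$ on $\varphi$ and $W$ denote derivatives in these coordinates.

By Proposition~\ref{P:eta}(1), there is a symmetric bilinear map $\Gamma:V\times V\to V$, depending holomorphically on $t$, with
\[ \partial_v\partial_wf=\partial_{\Gamma(v,w)}f\qquad\text{for all }f\in\cW . \]
Let $y$ be a variable in $V^*$, write $y_v=y(v)$, and define
\[ d_v=\partial_v+y_v\,\partial_Z . \]
We treat $y$ as a constant when differentiating. Thus $d_v$ is the derivative along a section on which $Z$ is affine with differential $y$. Replacing $Z$ by $Z+\ell(t)$ and $y$ by $y+d\ell$, with $\ell$ affine, does not change $d_v$.

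\begin{defn}
Put
\[ Q_{vw}=(d_vd_w-d_{\Gamma(v,w)})W,\qquad x_v=\frac{d_v\varphi}{\varphi},\qquad\kappa=\frac{\varphi^2}{\varphi_Z}. \]
\end{defn}

None of these depends on the branches of $Z$ and $W$. At a general point of $\cX$, the covector $x=(x_v)_{v\in V}$ is an invertible affine function of $y$, so it can be used as the variable in place of $y$. Writing $\Gamma=\Gamma(v,w)$, we have
\[ Q_{vw}=\varphi_Zy_vy_w+\varphi_vy_w+\varphi_wy_v+W_{vw}-\varphi y_\Gamma-W_\Gamma . \]
Completing the square gives
\begin{equation}\label{E:Q}
Q_{vw}=\kappa\,\big(x_vx_w-x_{\Gamma}-D_{vw}\big),\qquad
D_{vw}=\frac{\varphi_v\varphi_w-\varphi\varphi_\Gamma-\varphi_Z(W_{vw}-W_\Gamma)}{\varphi^2}.
\end{equation}
The function $D_{vw}$ does not involve $y$. By the first formula in \eqref{E:Q}, it is a single-valued function on $\cX$.

\begin{lemma}\label{L:local}
Let $q\in\Sigma\cup P$, and let $\omega$ and $\eta$ have orders $m$ and $k$ along $q$. Take the branches of $Z$ and $W$ that vanish along $q$, write $Z=z^{m+1}$, and substitute $y=Z\rho$. Let $\mathcal R$ be the ring of polynomials in $\rho$ whose coefficients are holomorphic in $(t,z)$. Then $x_v\in\mathcal R$ and $Q_{vw}\in z^{k+1}\mathcal R$, and $d_v$ preserves $z^{k+1}\mathcal R$.
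\end{lemma}
\begin{proof}
On functions of $(t,z)$ we have $d_v=\partial_v+\frac{\rho_v}{m+1}z\partial_z$, and $d_v\rho_w=-\rho_v\rho_w$. The claims follow because $W$ is divisible by $z^{k+1}$ and $\varphi$ is $z^{k-m}$ times a unit.
\end{proof}

Let $\Delta=\sum(k+1)q$, where $q$ runs over the zeros of $\eta$ outside $\Sigma\cup P$ and $k\ge1$ is the order of $q$. On each fiber, $\deg\Delta\le4(g-1)$.

\begin{lemma}\label{L:poles}
The function $D_{vw}$ is meromorphic with polar divisor at most $\Delta$. Near the support of $\Delta$, the polynomials $\kappa$, $\kappa x_v$, $\kappa x_v^2$ and $\kappa D_{vw}$ in $y$ have holomorphic coefficients.
\end{lemma}
\begin{proof}
By \eqref{E:Q}, $D_{vw}$ is holomorphic away from the zeros of $\omega$ and $\eta$. Near $q\in\Sigma\cup P$, the function $1/\kappa=(Z\partial_Z\log\varphi)/(Z\varphi)$ has a pole of order at most $k+1$. So $D_{vw}=x_vx_w-x_\Gamma-Q_{vw}/\kappa$ is holomorphic there by Lemma~\ref{L:local}.

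Near a point of $\Delta$, the coefficients of $Q_{vw}$ are holomorphic, those of $x_v$ have at most simple poles, and $\kappa$ vanishes to order exactly $k+1\ge2$. The remaining claims follow.
\end{proof}

Let $P'\subset P$ be the set of points where $\eta\ne0$, so that $|P\setminus P'|\le2(g-1)$. For $p\in P'$ define $x(p)=d\log\varphi(p(t))\in V^*$.

\begin{lemma}\label{L:periodic}
Let $p\in P$ and give $y$ the constant value $d\big(Z(p(t))\big)$. Then every $Q_{vw}$ vanishes along $p$. If $p\in P'$, then
\begin{equation}\label{E:periodic}
x_v(p)\,x_w(p)=x_{\Gamma(v,w)}(p)+D_{vw}(p).
\end{equation}
\end{lemma}
\begin{proof}
The function $Z(p(t))$ is affine, so for this value of $y$ the operator $d_v$ differentiates along $p$. The function $W(p(t))$ lies in $\cW$, so $Q_{vw}=0$ along $p$. Equation \eqref{E:periodic} follows from \eqref{E:Q}, since $1/\kappa$ is holomorphic near a point of $P'$.
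\end{proof}

\section{Proof of Theorems~\ref{T:Veech} and~\ref{T:prim}}\label{S:main}

Fix $t_0\in B$. For $u\in V$, let $n(u)+1$ be the dimension of the space of functions on $X_{t_0}$ spanned by $1$ and the $D_{uw}$ with $w\in V$. Call $u$ \emph{holomorphic} if its image in $H^1(X_{t_0};\C)$ has type $(1,0)$. Since $T=V\oplus\C\omega$ contains $\overline\omega$, the holomorphic vectors form a proper subspace of $V$.

We will use the following two results. The first applies when some $n(u)$ is comparable to $e$. The second is the only place where the proof of the bound uses primitivity.

\begin{thm}\label{T:S1}
Suppose that $u$ is not holomorphic and that $j\,n(u)\ge e-1$ for an integer $j\ge0$. Then $|P|\le(20j+12)(g-1)+|\Sigma|$.
\end{thm}

\begin{thm}\label{T:S2}
Suppose that $(X,\omega)$ is primitive. Then $t_0$ can be chosen with the following property. If $S\subset P'$ and the covectors $x(p)$, $p\in S$, span an affine space of dimension less than $e/2$ at $t_0$, then $|S|\le18(g-1)$.
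\end{thm}

\begin{proof}[Proof of Theorem~\ref{T:Veech} given Theorem~\ref{T:S1}:]
For a Veech surface $e=1$, so we may take $j=0$. The statement about sections follows from \cite[Theorem 1.1]{Api}, since $|\Sigma|\le2(g-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:prim} given Theorems~\ref{T:S1} and~\ref{T:S2}:]
The second assertion is Theorem~\ref{T:AW}, so we need only bound $|P|$. We may assume $P'\neq\emptyset$. Choose $t_0$ as in Theorem~\ref{T:S2}.

Let $\cA\subset\C^{P'}$ be spanned by $1$ and the functions $p\mapsto x_v(p)$, so that $\dim\cA\le e+1$. For $v\in V$ consider the map $M_v:\cA\to\C^{P'}/\cA$ given by multiplication by $x_v$. Let $\nu$ be the maximal rank of these maps, and choose a non-holomorphic $u$ for which $M_u$ has rank $\nu$. Equation \eqref{E:periodic} shows that $\nu\le n(u)$.

If $4\nu\ge e-1$, then Theorem~\ref{T:S1} with $j=4$ gives $|P|\le92(g-1)+|\Sigma|\le94(g-1)$. So suppose that $4\nu\le e-2$.

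Let $\cA'=\ker M_u$. It contains the constants and has codimension $\nu$ in $\cA$. Each $M_v$ sends $\ker M_u$ into the image of $M_u$, since otherwise $M_u+\varepsilon M_v$ would have larger rank for small $\varepsilon\neq 0$. Hence $\cA\cA'\subset\cA+x_u\cA$, and $\dim\cA\cA'\le\dim\cA+\nu$.

Take the partition $P'=\bigsqcup S_i$ from Theorem~\ref{T:Kneser}, and put $r_i=\dim\cA|_{S_i}$ and $r_i'=\dim\cA'|_{S_i}$. Then
\[ \sum(r_i+r_i'-1)\le\dim\cA+\nu,\qquad\sum r_i'\ge\dim\cA-\nu,\qquad r_i'\ge1 . \]
Put $s=\lceil e/2\rceil$, so that $2\nu\le s-1$. The inequalities above give
\begin{equation}\label{E:parts}
\sum(r_i-1)\le2\nu\le s-1,\qquad\sum r_i\le2s+1+\nu .
\end{equation}
In particular every $r_i$ is at most $s$.

Go through the parts in order and collect them into groups. Start a new group whenever adding the next part would make the sum of the $r_i$ in the current group exceed $s$. If $S_i$ starts a new group, then the sum in the previous group is at least $s-(r_i-1)$. With five or more groups we would have $\sum r_i\ge4s-2\nu+1$. By \eqref{E:parts} this forces $2s\le3\nu$, which contradicts $2\nu\le s-1$. So there are at most four groups.

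If $S$ is the union of the parts in one group, then the covectors $x(p)$, $p\in S$, span an affine space of dimension $\dim\cA|_S-1\le s-1<e/2$. Theorem~\ref{T:S2} now gives $|P'|\le72(g-1)$, and so $|P|\le74(g-1)$.
\end{proof}

\section{Proof of Theorem~\ref{T:S2}}

Throughout this section $(X,\omega)$ is primitive. Its marked orbit is dense in $\N$, so primitive surfaces are dense in $B$.

For $p_0\in P'$ put $\psi=\varphi/\varphi(p_0(t))$. Let $q$ be a critical point of $\psi$ with finite critical value $b(t)$ and local degree $k\ge2$. Near $q$ there is a coordinate $z$ with
\begin{equation}\label{E:puiseux}
\psi=b(t)+z^k,\qquad Z=\sum_{n\ge0}a_n(t)z^n .
\end{equation}

\begin{lemma}\label{L:essential}
There is an $n$ not divisible by $k$ such that $a_n$ is not identically zero.
\end{lemma}
\begin{proof}
Suppose not, and consider a primitive fiber $X_t$. Near $q$, the function $\omega/d\psi$ is a function of $\psi$. So $\psi$ and $\omega/d\psi$ generate a proper subfield of the function field of $X_t$. This subfield defines a map of degree greater than one under which $\omega$ is the pullback of a one-form. That form is holomorphic because its pullback is. This contradicts primitivity.
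\end{proof}

Let $n_q$ be the least such $n$. Choose $t_0$ so that the following hold.
\begin{itemize}
\item For every $p_0$ and $q$, we have $a_{n_q}(t_0)\ne0$.
\item For every $p_0$, the conclusion of Lemma~\ref{L:crit} holds for $\psi$ at $t_0$.
\item For every $S\subset P'$, the dimension of the affine span of $\{x(p):p\in S\}$ is constant near $t_0$.
\end{itemize}
These are finitely many conditions, and each holds outside a nowhere dense set.

\begin{proof}[Proof of Theorem~\ref{T:S2}:]
Let $S$ be nonempty, with affine span of dimension $s<e/2$. Pick $p_0\in S$, define $\psi$ as above, and put $\psi_p(t)=\psi(p(t))$ for $p\in S$. Since $d\log\psi_p=x(p)-x(p_0)$, the differentials of the $\psi_p$ have constant rank $s$ near $t_0$. So all the $\psi_p$ are holomorphic functions of $s$ of them.

Let $U\subset V$ be the common kernel of the $d\psi_p$ at $t_0$, so that $\dim U=e-s>s$. By the chain rule, the restrictions $\Hess\psi_p|_U$ span a space of dimension at most $s$. On the other hand, the differentials $db|_U$ of the critical values span $U^*$, so their squares span a space of dimension at least $e-s$. Hence there is a tensor $A=\sum_iv_i\otimes w_i\in\operatorname{Sym}^2U$ that annihilates every $\Hess\psi_p$ but does not annihilate $db^2$ for some critical value $b$.

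Let $\nabla_v$ be the derivative in the direction $v$ with $\psi$ held fixed, and define
\[ f=\sum_i\nabla_{v_i}\nabla_{w_i}Z\quad\text{on }X_{t_0}. \]
This is a single-valued meromorphic function, because branches of $Z$ differ by affine functions of $t$. We make three observations about it.

First, $f$ is not identically zero. Consider a critical point $q$ whose value $b$ satisfies $db^2(A)\neq0$, and put $n=n_q$. By \eqref{E:puiseux} and the minimality of $n_q$, the coefficient of $z^{n-2k}$ in $f$ is
\[ a_n(t_0)\,\frac nk\left(\frac nk-1\right)db^2(A)\neq0 . \]

Second, $f$ vanishes at every $p\in S$ that is not a critical point. Near such a point, $(t,\psi)$ are coordinates and $Z(t,\psi_p(t))$ is affine in $t$. Differentiating twice in directions $v,w\in U$ gives $\nabla_v\nabla_wZ+Z_\psi\Hess\psi_p(v,w)=0$. Now evaluate on $A$.

Third, $f$ has poles only at critical points with finite value. Indeed, near a pole of $\psi$ we can write $\psi=z^{-k}$, and then $\nabla_v$ is the derivative with $z$ fixed. By \eqref{E:puiseux}, the pole of $f$ at a critical point of local degree $k$ has order at most $2k-1$. If that point is in $S$, then $db|_U=0$ and the order is at most $k-1$.

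Since $f$ has as many zeros as poles, we obtain
\[ |S|\le\sum(2k-1)\le3\sum(k-1)\le3(2g-2+2\deg\varphi)\le18(g-1), \]
where the sums run over the critical points of $\psi$.
\end{proof}

\section{Proof of Theorem~\ref{T:S1}}

We restrict the family $\cX$, and all the objects of Section~\ref{S:eq}, to a small disk $t=t_0+\tau u$ on which $u$ remains non-holomorphic. Let $L_i$ be the space of meromorphic functions on the restricted family with polar divisor at most $i\Delta$, and let $\cO=\bigcup_i L_i$. Let $I\subset\cO[x]$ be the ideal generated by the polynomials $x_vx_w-x_{\Gamma(v,w)}-D_{vw}$.

The first lemma eliminates all the unknowns except $x_u$.

\begin{lemma}\label{L:elim}
After shrinking the disk, $I$ contains a polynomial
\[ F=\alpha\,(x_u^2-D_{uu})-\beta x_u-\beta' \]
with $\alpha,\beta,\beta'\in L_j$ and $\alpha\ne0$.
\end{lemma}
\begin{proof}
Reducing $x_ux_wx_v$ modulo $I$ in two ways gives
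\[ D_{uw}x_v\equiv x_{\Gamma(\Gamma(w,v),u)-\Gamma(\Gamma(u,w),v)}+D_{wv}x_u+D_{\Gamma(w,v),u}-D_{\Gamma(u,w),v}. \]
By Lemma~\ref{L:poles}, all the functions $D$ lie in $L_1$. It follows by induction that if $\mu$ is a product of at most $j$ functions of the form $D_{uw}$, then
\begin{equation}\label{E:reduce}
\mu\,x_{\Gamma(u,u)}\in x_{v_\mu}+L_jx_u+L_j+I
\end{equation}
for some holomorphic map $v_\mu$ from the disk to $V$.

On $X_{t_0}$, the span of $1$ and the $D_{uw}$ contains functions with $n(u)+1$ different orders at a given point. So the products $\mu$ have at least $j\,n(u)+1\ge e$ different orders there. Choose $e$ products $\mu_1,\dots,\mu_e$ that are linearly independent on $X_{t_0}$, and hence on nearby fibers.

Since $V/\C u$ has dimension $e-1$, there are holomorphic functions $f_i(\tau)$, not all zero, with $\sum f_iv_{\mu_i}\in\C u$. Put $\alpha=\sum f_i\mu_i\ne0$. By \eqref{E:reduce}, $\alpha x_{\Gamma(u,u)}\in L_jx_u+L_j+I$. Finally, $x_{\Gamma(u,u)}\equiv x_u^2-D_{uu}$ modulo $I$.
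\end{proof}

Put $G=\kappa F$ and $d=d_u$. Then $G$ is a quadratic polynomial in the single variable $y_u$, with leading coefficient $c=\alpha\varphi_Z\ne0$. By \eqref{E:Q},
\begin{equation}\label{E:G}
G\text{ is a linear combination of the }Q_{vw}\text{ with coefficients in }\cO[x].
\end{equation}
Write $G=c(y_u-h_1)(y_u-h_2)$ locally, and for a root $h$ put $\dot h=\partial_\tau h+h\,\partial_Zh$.

\begin{lemma}\label{L:nofoliation}
For neither root does $\dot h$ vanish identically.
\end{lemma}
\begin{proof}
Suppose that $\dot h=0$. After passing to a smaller disk, adjoining the corresponding root of $F$ gives a smooth family of compact Riemann surfaces $Y_\tau$ covering $X_\tau$ with degree at most two. On this family $h$ is a multivalued meromorphic function, and we may assume that its poles lie along disjoint sections. Continuation along a loop $\gamma$ adds an affine function with derivative $u(\gamma)$ to $Z$, so it adds $u(\gamma)$ to $h$.

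The meromorphic vector field $\xi=\partial_\tau+h\partial_Z$ satisfies $\xi\tau=1$, $\xi h=0$ and $\xi Z=h$. Suppose that $h$ has a pole. At a general point of the polar section, choose coordinates $(\tau,\zeta)$ with $h=\zeta^{-k}$ and $k\geq1$. In these coordinates $\xi=\partial/\partial\tau$. Thus $h=\partial Z/\partial\tau$ is holomorphic, which is absurd.

So $h$ has no poles, and its differential along $Y_\tau$ is a holomorphic one-form representing the pullback of $u$. Pullback on cohomology is injective and preserves Hodge types. Hence $u$ is holomorphic, contrary to hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:S1}:]
We construct a nonzero function $R$ that vanishes on $P$, and then count its poles. Let $\Res_{2,l}$ denote the resultant in $y_u$ of polynomials of formal degrees $2$ and $l$.

\head{Part 1: The function $R$.} If the discriminant of $G$ is not identically zero, put
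\[ R=\Res_{2,3}(G,dG)=-c^5(h_1-h_2)^2\,\dot h_1\dot h_2 . \]
If $h_1=h_2=h$ identically, put
\[ R=c^3\dot h^2,\qquad\text{so that}\qquad4R^2=\Res_{2,4}(G,d^2G). \]
These formulas follow from $dG|_{y_u=h_1}=-c(h_1-h_2)\dot h_1$ in the first case and $d^2G|_{y_u=h}=2c\dot h^2$ in the second.

A change of branch of $Z$ only translates $y_u$, so $R$ is a single-valued meromorphic function on the family. It is nonzero by Lemma~\ref{L:nofoliation}. It is holomorphic wherever $Z$ is a fiber coordinate and $G$ has holomorphic coefficients. By \eqref{E:G}, this includes all points away from the zeros of $\omega$ and $\eta$.

\head{Part 2: Poles along $\Delta$.} Let $z$ be a local equation for a section that has multiplicity $k+1$ in $\Delta$. By Lemma~\ref{L:poles}, $z^{j(k+1)}G$ has holomorphic coefficients. Multiplying $G$ by a function leaves the roots unchanged, so it multiplies $R$ by the fifth or third power of that function. Hence the poles of $R$ along $\Delta$ are bounded by $5j\Delta$.

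\head{Part 3: Orders along $\Sigma\cup P$.} Let $\omega$ and $\eta$ have orders $m$ and $k$ along $q\in\Sigma\cup P$. By Lemma~\ref{L:local} and \eqref{E:G}, the polynomials $G$, $dG$ and $d^2G$ lie in $z^{k+1}\mathcal R$. The substitution $y_u=Z\rho_u$ multiplies $\Res_{2,l}$ by $Z^{2l}$. So in the two cases of Part 1, the order of $R$ along $q$ is at least
\[ 5(k+1)-6(m+1)\qquad\text{or}\qquad3(k+1)-4(m+1), \]
respectively. At a zero of $\omega$, the pole of $R$ therefore has order at most $6m+1$. At a point of $P\setminus P'$ we have $m=0$ and $k\ge1$, so $R$ vanishes.

Now let $p\in P'$, and give $y$ the constant value in Lemma~\ref{L:periodic}. By \eqref{E:G}, $G$ vanishes identically along $p$. So do $dG$ and $d^2G$, which are its derivatives along $p$. These polynomials have holomorphic coefficients near $p$ and share a root, so $R$ vanishes along $p$.

\head{Part 4: The count.} Choose a fiber on which $R$ is not identically zero. There $R$ vanishes at every point of $P$, so
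\[ |P|\le5j\deg\Delta+\sum_{q\in\Sigma}(6m_q+1)\le20j(g-1)+12(g-1)+|\Sigma|, \]
where $m_q$ is the order of $\omega$ at $q$.
\end{proof}

\end{document}
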